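# The generic rank of tensors and the dimensions of Grassmann secant varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is an absolute constant $C$ such that, whenever $n_1\cdots n_r\ge C(n_1+\dots+n_r)^2$, all secant varieties of the Segre variety of format $n_1\times\dots\times n_r$ have the expected dimension. This proves the Abo–Ottaviani–Peterson conjecture in a range that is optimal up to the value of $C$, and gives the exact generic rank for almost all tensor formats of each order $r\geq 3$. We also prove that all secant and Grassmann secant varieties of an $n$-dimensional invariant variety in an irreducible representation of dimension at least $60(n+1)^3$ have the expected dimension, under a condition on 3-jets at one point. This solves the simultaneous Waring problem in degrees $d\ge4$, and the Baur–Draisma–de Graaf conjecture for $\mathrm{Gr}(k,m)$ with $4\le k\le m/2$, up to finitely many cases.

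## 1. Introduction

We work over $\mathbb C$. Let $Z\subset\mathbb P(V)$ be an irreducible nondegenerate variety of dimension $n$, and put $M=\dim V$. The variety $Z$ is *nondefective* if, for every $s$, the cone over its $s$-th secant variety has dimension $\min\{s(n+1),M\}$.

Chiantini and Coppens [CC] studied the *Grassmann secant varieties* $G_{h,k}(Z)$, where $0\le h\le k<M$. This is the closure of the set of $h$-planes contained in a $k$-plane spanned by points of $Z$. Its expected dimension is
$$\min\{(k-h)(h+1)+n(k+1),\ (M-1-h)(h+1)\}.$$
For Veronese varieties, finding this dimension is Terracini's problem of writing $h+1$ general forms as combinations of the same powers of linear forms. For Segre varieties, it is the problem of the generic rank of tensors with one more factor.

### Previous results

The Veronese case with $h=0$ is the Alexander–Hirschowitz theorem [AH], and the case $h=1$ is in [BBC]. The defective Segre varieties are the subject of the conjecture of Abo, Ottaviani and Peterson [AOP], and the defective Grassmannians are the subject of the conjecture of Baur, Draisma and de Graaf [BDG].

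Exact generic ranks of tensors were known for special families of formats. These include Strassen's three-way formats satisfying divisibility conditions [S], the formats $m\times m\times m$ (Lickteig [L]), the formats $2\times\dots\times2$ [CGG], and the unbalanced formats and further families in [AOP]. Even for $m\times\dots\times m$ tensors of order at least four, [AOP] in general leaves about $m$ candidates for the generic rank.

The best general result I know is due to Taveira Blomenhofer and Casarotti [BC]. If $Z$ is invariant under a group acting irreducibly on $V$, its $s$-th secant variety has the expected dimension whenever $|s-M/(n+1)|\ge n+1$. The remaining window is the one that determines the generic rank. It was closed for Segre–Veronese varieties with all degrees at least three in [GO, ABGO]. With one factor of degree one, [ABGO, Theorem 1.2] again leaves a window.

### New results

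**Theorem A.** *There is an absolute constant $C$ with the following property. If $n_1,\dots,n_r\ge2$ and*
$$n_1\cdots n_r\ \ge\ C\,(n_1+\dots+n_r)^2,$$
*then the Segre variety $\mathbb P^{n_1-1}\times\dots\times\mathbb P^{n_r-1}$ is nondefective. In particular, the generic rank in this format is*
$$\left\lceil \frac{n_1\cdots n_r}{n_1+\dots+n_r-r+1}\right\rceil .$$

The hypothesis is optimal up to the constant. The formats $2\times2\times m\times m$, and $3\times m\times m$ with $m$ odd, are defective [AOP, S], and for them the ratio $\prod n_i/(\sum n_i)^2$ tends to $1$ and $3/4$ respectively.

Theorem A covers:

- all but finitely many formats $m\times\dots\times m$ of order at least three;
- a set of formats of density one, for each fixed order $r\ge3$;
- all three-way formats $a\ge b\ge c$ with $a\le bc/(9C)$, whereas those with $a\ge bc$ are defective.

The next theorem uses a condition (J), defined in Section 3. It asks that $3n+4$ specified derivatives of order at most three be independent at one point of $Z$.

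**Theorem B.** *Let a group $G$ act linearly and irreducibly on $V$, and let $M=\dim V$. Let $Z\subset\mathbb P(V)$ be an irreducible $G$-stable variety of dimension $n\ge2$ satisfying (J). Let $a\ge1$ satisfy*
$$\frac{aM}{a+n}\ge 60(n+1)^2 .$$
*Then $G_{a-1,k}(Z)$ has the expected dimension for every $k$. If $a\le M-n$, the Segre product $\mathbb P^{a-1}\times Z$ is nondefective.*

*In particular, if $M\ge60(n+1)^3$, then $Z$ is nondefective and every $G_{h,k}(Z)$ has the expected dimension.*

**Corollary C (simultaneous Waring problem).** *Let $n\ge2$, $d\ge3$, $M=\binom{n+d}{d}$ and $1\le a\le M$. Suppose that $M\ge60(n+1)^3$, which holds for all but finitely many $(n,d)$ with $d\ge4$, or that $a,n\ge720$. Then the least number of $d$-th powers of linear forms whose span contains $a$ general forms of degree $d$ in $n+1$ variables is*
$$\max\{a,\lceil aM/(a+n)\rceil\}.$$

**Corollary D.** *The Grassmannian $\mathrm{Gr}(k,m)\subset\mathbb P(\bigwedge^k\mathbb C^m)$ is nondefective if $4\le k\le m/2$ and $m\ge10^5$.*

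By [MM, Theorem 1.5], a variety of dimension $n$ in $\mathbb P^{M-1}$ with nondegenerate Gauss map is $s$-identifiable if $(s+1)(n+1)\le M$ and it is not $(s+1)$-defective. So in the formats of Theorem A, a general tensor of rank $s$ has a unique decomposition whenever $(s+1)(\sum n_i-r+1)\le\prod n_i$.

The constant $C$ given by the proof is effective but very large. I do not prove the conjectures of [AOP] and [BDG] outside the stated ranges.

### Method

A small group of tangent spaces can be degenerated to a fixed subspace together with a few freely moving vectors. Many such vectors absorb the error term in an approximate nondefectivity statement and make it exact. Theorem B follows by doing this once. For Theorem A we do it at every stage of a recursive subdivision of the tensor.

The known ingredients are the stationarity argument of Ådlandsvik, Nenashev and [BC], the splitting method of [AOP], and the collision of three double points in a plane (see [CM, G]). Lemma 2 is a symmetric form of Rado's theorem on independent transversals. All of these are proved below in the form needed.

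## 2. Systems of subspaces

A *family* is an irreducible closed subvariety of a Grassmannian of $V$. Its *size* is the dimension of the subspaces it parametrizes. We describe families by their general members.

A *system* $S$ is a finite list of families, with repetitions allowed. Choose a general member of each entry independently. The *rank* of $S$ is the dimension of the sum of these members. Its *excess* is
$$e(S)=(\text{total size of }S)-\dim V .$$
We call $S$ *independent* if the sum is direct, *spanning* if the sum is $V$, and *good* if it is independent or spanning. By semicontinuity, special members and limits of sums give lower bounds for the rank.

Write $T_x$ for the tangent space to the cone $\hat Z$ at $x$. By Terracini's lemma, $Z$ is nondefective if and only if the system of $s$ tangent spaces is good for $s=\lfloor M/(n+1)\rfloor$ and for $s=\lceil M/(n+1)\rceil$.

**Splitting.** Suppose that $V=V'\oplus V''$ and that, over an irreducible set of parameters, each member of $S$ specializes to a sum $W'\oplus W''$. Suppose the $W'$ are general members of a system $S'$ in $V'$, and the $W''$ are general members of a system $S''$ in $V''$. Then
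$$\operatorname{rank}S\ge\operatorname{rank}S'+\operatorname{rank}S''.$$
The two systems may share parameters, because two nonempty open subsets of an irreducible variety meet. In particular, $S$ is good if $S'$ and $S''$ are good and their excesses are both $\le0$ or both $\ge0$.

The first lemma is a version of the stationarity lemma of [BC] for several families.

**Lemma 1.** *Let $V$ be an irreducible $G$-module, and let $S$ be a system of $G$-stable families. Let $\sigma$ be the sum of the sizes of the distinct families in $S$, and let $w\ge1$ be an integer. Suppose that the members of size greater than $w$, if any, are independent. If $|e(S)|\ge w\sigma$, then $S$ is good.*

*Proof.* Consider a subsystem of $S$ that is not independent. List its members of size greater than $w$ first. Let $W$ be the first member that meets the sum $U$ of the preceding ones nontrivially. Then $\dim W\le w$.

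Let $U_j$ be the sum of $U$ and $j$ further general members of each family used in $U$. We claim that $U_{w-1}=V$.

The numbers $\dim(W\cap U_j)$ are nondecreasing and lie between $1$ and $w$. So $W\cap U_j=W\cap U_{j+1}$ for some $j\le w-1$. The right side is symmetric in the members belonging to any one family. Hence $W\cap U_j$ does not change when one summand of $U_j$ is replaced by another general member of its family. Replacing the summands one at a time shows that $W\cap U_j$ is a nonzero subspace $f(W)$ depending only on $W$.

The rational map $f$ is $G$-equivariant, so its values span $V$. A general $U_j$ contains $f(W)$ for general $W$. Hence $U_j=V$, which proves the claim.

Suppose $e(S)\le-w\sigma$. If $S$ were not independent, the claim would give $\dim V\le\dim U+(w-1)\sigma<\dim V$. So $S$ is independent.

Suppose $e(S)\ge w\sigma$. Set aside $w-1$ members of each family, or all its members if there are fewer. The remaining subsystem has positive excess, so it is not independent. By the claim, it spans $V$ together with the members set aside. ∎

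**Definition.** Let $L$ be a system of total size $\ell$, and let $\kappa\ge1$. An *exchange of freedom $\kappa$* for $L$ is an irreducible variety of flags $W^-\subset W^+$, with $\dim W^-=\ell-\kappa$, having the following property. For a general flag there is an irreducible variety $\Gamma\subset V$ such that:

1. $W^+\subset W^-+\langle\Gamma\rangle$;
2. for general $\gamma_1,\dots,\gamma_\kappa\in\Gamma$, the space $W^-+\langle\gamma_1,\dots,\gamma_\kappa\rangle$ is contained in a limit of sums of members of $L$.

Suppose $S$ contains $m$ disjoint copies of $L$. *Performing $m$ exchanges* produces two systems. In $S^-$ each copy is replaced by the family of the $W^-$. In $S^+$ each copy is replaced by the family of the $W^+$.

**Lemma 2.** *If $S^-$ is independent and $S^+$ is spanning, then $S$ is good.*

*Proof.* A general point of $\Gamma$ lies outside any given subspace that does not contain $\Gamma$. So for any subspace $U$, adding general members of $L$ to $U$ gives a space of dimension at least
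$$\min\{\dim(U+W^-)+\kappa,\ \dim(U+W^+)\}.$$
Apply this to the $m$ copies in turn. We obtain
$$\operatorname{rank}S\ge\min_{0\le j\le m}\{r_j+(m-j)\kappa\},$$
where $r_j$ is the rank when $j$ copies are replaced by $W^+$ and the others by $W^-$.

Take $m$ general flags, and let $U$ be the sum of the other members of $S$ and all the $W_i^-$. The function $I\mapsto\dim(U+\sum_{i\in I}W_i^+)$ is submodular and equals $r_{|I|}$. Thus $r_j$ is concave in $j$, and the minimum occurs at $j=0$ or $j=m$. The two values are the total size of $S$ and $\dim V$. ∎

## 3. Three colliding tangent spaces

Let $\dim Z=n\ge2$. Let $\varphi(u,v)$ be a holomorphic germ from $(\mathbb C^2,0)$ to the smooth locus of $\hat Z$, with $\varphi,\varphi_u,\varphi_v$ independent. Complete these three vectors to a frame of $T_{\varphi(u,v)}$ by $\tau_1,\dots,\tau_{n-2}$. Evaluating at the origin, put
$$
\begin{aligned}
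Q^0&=\langle\varphi,\varphi_u,\varphi_v,\varphi_{uu},\varphi_{uv},\varphi_{vv},\ \tau_i,(\tau_i)_u,(\tau_i)_v\ (1\le i\le n-2)\rangle,\\
Q^-&=Q^0+\langle\varphi_{uuv},\varphi_{uvv}\rangle,\\
Q^+&=Q^-+\langle\varphi_{uuu},\varphi_{vvv}\rangle .
\end{aligned}
$$
The space $Q^0$ is spanned by the values and first derivatives of all sections of the tangent bundle of $\hat Z$ along $\varphi$. So all three spaces depend only on the 3-jet of $\varphi$.

**Condition (J).** *For some germ $\varphi$, we have $\dim Q^+=3n+4$.*

The 3-jets of germs form an irreducible variety. Under (J) we therefore obtain families $Q^0,Q^-,Q^+$ of sizes $3n$, $3n+2$ and $3n+4$. They are $G$-stable if $Z$ is.

**Lemma 3 (triple exchange).** *Under (J), the flags $Q^-\subset Q^+$ form an exchange of freedom $1$ for three tangent spaces.*

*Proof.* Fix $c\ne0$. The binary cubic $g=u^3-cv^3$ has distinct linear factors. Choose a triangle $p_1,p_2,p_3\in\mathbb C^2$ whose sides are parallel to the three lines $g=0$. Let $U_0$ be the limit of $\sum_iT_{\varphi(tp_i)}$ as $t\to0$.

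Let $\mathcal D$ be the space of functionals spanned by values and first derivatives at the $p_i$. Up to a scalar, the only polynomial of degree at most three killed by $\mathcal D$ is the product of the three sides. Its leading form is $g$.

Let $\delta$ be a functional on forms of degree $j\le3$, with $\delta(g)=0$ if $j=3$. By the preceding paragraph, some $\Delta\in\mathcal D$ vanishes in degrees below $j$ and equals $\delta$ in degree $j$. Write $\varphi_j$ for the degree $j$ Taylor term of $\varphi$. Then
$$\delta(\varphi_j)=\lim_{t\to0}t^{-j}\Delta\big(\varphi(tu,tv)\big)\in U_0 .$$
The same argument, using only values at the three points, puts $\tau_i,(\tau_i)_u,(\tau_i)_v$ in $U_0$. Hence
$$U_0\supset Q^-+\langle c\varphi_{uuu}+\varphi_{vvv}\rangle.$$
Take $\Gamma=\{c\varphi_{uuu}+\varphi_{vvv}:c\in\mathbb C\}$. ∎

**Lemma 4.** *Condition (J) holds for:*

1. *Veronese varieties with $n\ge2$ and $d\ge3$;*
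2. *Segre varieties whose factors can be divided into three groups, each of total dimension at least $2$;*
3. *Grassmannians $\mathrm{Gr}(k,m)$ with $k\ge3$ and $m-k\ge6$.*

*Proof.* In each case the standard affine chart $T=\mathbb C^n$ has a parametrization $\Phi=\sum\Phi_j$. Here $\Phi_j$ is homogeneous of degree $j$, and the $\Phi_j$ take values in independent subspaces of $V$. Regard $\Phi_j$ as a linear map on $S^jT$.

Take $\varphi=\Phi|_P$ for a plane $P\subset T$. It suffices that $\Phi_2$ be injective on $P\cdot T\subset S^2T$ and that $\Phi_3$ be injective on $S^3P$. Indeed, then $\dim Q^+=1+n+(2n-1)+4$.

(1) Both conditions hold for every $P$.

(2) Write $T=T_1\oplus T_2\oplus T_3$ according to the groups. Choose $P$ projecting injectively to each $T_i$, and identify $P$ with its three images. The component of $\Phi_3$ in $T_1\otimes T_2\otimes T_3$ is injective on $S^3P$.

An element of $P\cdot T$ is the symmetrization of $\omega_1+\omega_2+\omega_3$, with $\omega_j\in P\otimes T_j$. If $\Phi_2$ kills it, the components in $T_i\otimes T_j$ give $\omega_j=-\omega_i^{\,t}$ for $i\ne j$. So the $\omega_j$ lie in $P\otimes P$, are equal, and are skew. The symmetrization is therefore zero.

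(3) Here $T=\mathbb C^k\otimes\mathbb C^{m-k}$, with bases $e_i$ and $f_j$ of the two factors, and $\Phi_j$ is given by the $j\times j$ minors. Let $P$ be spanned by
$$p=\sum_{i=1}^3e_i\otimes f_i,\qquad p'=\sum_{i=1}^3e_i\otimes f_{i+3}.$$
The four coefficients of $\bigwedge_{i=1}^3(uf_i+vf_{i+3})$ are independent, so $\Phi_3$ is injective on $S^3P$.

Suppose that $\Phi_2(p\cdot x+p'\cdot x')=0$, and write $x_l,x'_l\in\mathbb C^k$ for the columns of $x,x'$. For $l>6$ and $j\le3$ we get $e_j\wedge x_l=e_j\wedge x'_l=0$, so $x_l=x_l'=0$. For distinct $j,l\le3$ we get
$$e_j\wedge x_l=e_l\wedge x_j,\qquad e_j\wedge x'_{l+3}=e_l\wedge x'_{j+3},\qquad e_j\wedge x_{l+3}=e_l\wedge x'_j .$$
These equations force $x_l,x'_l,x_{l+3},x'_{l+3}$ to be multiples of $e_l$. Comparing coefficients gives $x=cp'$ and $x'=-cp$ for one scalar $c$. So $p\cdot x+p'\cdot x'=0$. ∎

## 4. Proof of Theorem B

Put $D=n+1\ge3$ and $s_0=aM/(a+n)$. Assume first that $a\le M-n$, which is equivalent to $s_0\le M-n$. Let $s$ be $\lfloor s_0\rfloor$ or $\lceil s_0\rceil$, and put $c=M-s$. Then
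$$s\ge60D^2,\qquad c\ge n .$$

Let $\dim A=a$. For a flag $J\subset W\subset V$ and a general $\lambda\in A$, write
$$[J,W]=A\otimes J+\lambda\otimes W .$$
Call $\dim J$ its *height* and $\dim W/J$ its *weight*. A tangent space of $\mathbb P(A)\times Z$ is $[\langle x\rangle,T_x]$, of height $1$ and weight $n$. A *fibre* is $A\otimes x$, of height $1$ and weight $0$.

We must show that $s$ tangent spaces form a good system. Their excess is $e=sn-ac$, and $|e|<a+n$.

To split $A$ into summands, we assign each member to one summand by specializing its vector $\lambda$ into that summand. There the member keeps its form. In every other summand $A'$ it leaves $A'\otimes J$. If the total height is $s$, the excess in a summand of dimension $\alpha$ is the weight assigned to it minus $\alpha c$.

We use two exchanges. Both preserve total height.

**First exchange.** Put $\Pi=\langle\varphi,\varphi_u,\varphi_v\rangle$. Apply the proof of Lemma 3 to three tangent spaces with the same $\lambda$. This gives the exchange $[\Pi,Q^-]\subset[\Pi,Q^+]$, with weights $3n-1$ and $3n+1$.

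**Second exchange.** The flags $[T_x,T_x]\subset[T_x,Q^0]$, where $x=\varphi(0)$, form an exchange of freedom $n$ for one tangent space and $n$ fibres. The weights are $0$ and $2n-1$.

To see this, let $\Phi:(\mathbb C^n,0)\to\hat Z$ lift a local chart, with $\Phi(0)=x$. Place the fibres at $\Phi(tw_i)$ for a general basis $w_1,\dots,w_n$. The limit of the sum contains $A\otimes T_x$ and the vectors
$$\lim_{t\to0}2t^{-2}\lambda\otimes\big(\Phi(tw_i)-\Phi(0)-t\,\partial_{w_i}\Phi(0)\big)=\lambda\otimes\partial_{w_i}^2\Phi(0).$$
The space $T_x$ and the vectors $\partial_w^2\Phi(0)$ span the second osculating space, which contains $Q^0$. So we may take $\Gamma$ to be the closure of $\{\lambda\otimes\partial_w^2\Phi(0):w\in\mathbb C^n\}$.

**Systems in $V$.** Consider a system whose families all lie in one of the sets $\{T_x,\Pi,Q^-\}$, $\{T_x,\Pi,Q^+\}$ or $\{T_x,Q^0\}$. Since $(3D+1)(4D+4)\le18D^2$, Lemma 1 gives:

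(a) Such a system is good if its excess has absolute value at least $18D^2$.

A general point of $Z$ increases the rank of any nonspanning system. So (a) implies:

(b) Such a system together with at least $19D^2$ general points of $Z$ is good, provided the total excess is at most $2n$.

**Case $a=1$.** Perform $19D^2$ exchanges of the first kind, which is possible because $s\ge57D^2$. The new excesses are $e\pm19D^2$. Apply (a) and Lemma 2.

**Case $2\le a\le2n$.** Perform $an$ exchanges of the first kind, and split $A$ into lines. Assign $n$ of the new members to each line, and distribute the remaining tangent spaces as evenly as possible.

First count each new member with weight $3n$. The excesses on the lines then sum to $e$ and differ pairwise by at most $n$. Each is an integer of absolute value at most
$$|e|/a+n(a-1)/a<n+1.$$
Hence the true excess on each line is at most $0$ for $S^-$, and lies in $[0,2n]$ for $S^+$.

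Each line also receives at least $\lfloor(s-6n^2)/2\rfloor\ge19D^2$ general points, from the tangent spaces assigned elsewhere. By (b), $S^-$ is independent and $S^+$ is spanning. Apply Lemma 2.

**Case $a>2n$.** Here $c\le ns_0/a+1\le s/2+2$, so $s-c\ge29D^2$. Split $A$ into summands of dimensions $\alpha_i\le n$, all but at most one of dimension $n$. Then
$$\sum\lfloor\alpha_ic/n\rfloor=\lfloor ac/n\rfloor,\qquad\sum\lceil\alpha_ic/n\rceil=\lceil ac/n\rceil .$$
If $e\le0$, assign at most $\lfloor\alpha_ic/n\rfloor$ tangent spaces to summand $i$. If $e\ge0$, assign at least $\lceil\alpha_ic/n\rceil$.

A fibre is contained in a tangent space. It therefore suffices to treat a summand of dimension $\alpha\le n$ with $p$ tangent spaces and $s-p$ fibres, where $p$ is $\lfloor\alpha c/n\rfloor$ or $\lceil\alpha c/n\rceil$.

Put $j=\lfloor c/n\rfloor\ge1$. Then $\alpha j\le p\le\alpha(j+1)$ and $p\le c$. Perform $\alpha$ exchanges of the second kind. At least $s-c-n^2\ge19D^2$ fibres remain. Split into lines, and assign to each line one new member and either $j-1$ or $j$ tangent spaces.

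For $S^-$, the weight on a line is at most $jn\le c$. For $S^+$, it is at least $jn+n-1\ge c$ and at most $c+2n$. Apply (b) and Lemma 2.

This proves that $\mathbb P^{a-1}\times Z$ is nondefective when $a\le M-n$.

**Grassmann secant varieties.** We use Terracini's correspondence (see [DF]). Let $a\le s\le M$. A general tensor $\sum_{i=1}^s\lambda_i\otimes x_i$ is an injective map $A^*\to V$, and its image is a general $a$-dimensional subspace of $\langle x_1,\dots,x_s\rangle$. So the cone over the $s$-th secant variety of $\mathbb P(A)\times Z$ has dimension $\dim G_{a-1,s-1}(Z)+a^2$. For $a\le M-n$ we obtain
$$\dim G_{a-1,s-1}(Z)=\min\{a(s-a)+sn,\ a(M-a)\},$$
which is the expected value.

If $a>M-n$, then $s>M-n$, and a general $(s-1)$-plane is spanned by points of $Z$ [CC, Proposition 1.1]. In this case $G_{a-1,s-1}(Z)$ is the whole Grassmannian, so it also has the expected dimension.

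The last assertion of the theorem follows from $aM/(a+n)\ge M/(n+1)$. ∎

**Proof of Corollaries C and D.** Lemma 4 gives (J) in both cases.

For $d\ge4$ we have $M\ge(n+1)^4/24$, and for fixed $n$ we have $M\to\infty$ as $d\to\infty$. So $M\ge60(n+1)^3$ with finitely many exceptions. For $d\ge3$ and $a,n\ge720$, use $M\ge(n+1)^3/6$ and $a(n+1)/(a+n)\ge360$. The number in Corollary C is the least $s\ge a$ for which $G_{a-1,s-1}(Z)$ is the whole Grassmannian.

For Corollary D we need $\binom mk\ge60(k(m-k)+1)^3$ when $m\ge10^5$. This is checked directly for $k=4,5,6$. For $k\ge7$ it follows from $\binom m7\ge60(m^2/4+1)^3$. ∎

## 5. Proof of Theorem A

Throughout this section $C$ is a sufficiently large integer. Constants implied by $O(\cdot)$ are absolute and do not depend on $C$.

### 5.1. Reduction to two large factors

Order the dimensions so that $a=n_1\ge b=n_2\ge\cdots$. Let $Z$ be the product of all factors but the first. Let $n$ be its dimension and $M$ the dimension of its ambient vector space. The hypothesis gives $M\ge C(a+n)$. Thus $a\le M-n$, and $n$ is large because $M\le2^n$.

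Suppose that $b\le n/8$. Then the factors of $Z$ can be divided into four groups, each of dimension at least $n/8$. Hence $M\ge(n/8)^4\ge60(n+1)^3$, and $Z$ satisfies (J) by Lemma 4. Theorem B applies.

From now on assume $b>n/8$. Let $Y\subset\mathbb P(E)$ be the product of the factors after the second, and put
$$\mu=\dim E,\qquad\nu=\dim Y+1,\qquad\text{so that }n=b+\nu-2 .$$
We have $C\le\mu\le2^\nu$, so $\nu$ is large. Also $\nu\le\mu$ and $\nu\le n<8b\le8a$.

Let $s$ be the floor or the ceiling of $ab\mu/(a+n)$, and put $q=s/a$ and $q'=s/b$. Then
$$q'\ge q\ge C,\qquad q'\ge\mu/10,\qquad a/b=q'/q. \tag{1}$$
We must show that $s$ tangent spaces form a good system. We will repeatedly halve the first two factors, and use exchanges to absorb the rounding error at each halving.

### 5.2. The families

A *block* is a space $A\otimes B\otimes E$ with $\alpha=\dim A\ge3$ and $\beta=\dim B\ge3$. In the table below, $\lambda\in A$, $\xi\in B$, $y\in\hat Y$ and $\gamma,\gamma'\in T_y$ are general, and $K\subset B$ is a general subspace of dimension $\kappa$.

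For $Q^\pm$ we use the germs
$$\varphi=\lambda(u,v)\otimes\xi(u,v)\otimes y(u,v),$$
where $\lambda(u,v)$ and $\xi(u,v)$ are general affine-linear maps and $y(u,v)$ is a general germ in $\hat Y$. These germs satisfy (J), by the proof of Lemma 4(2). Put $\psi=\xi(u,v)\otimes y(u,v)$ and $\chi=\lambda(u,v)\otimes y(u,v)$.

Each family has size $\alpha i+\beta j+\rho$, with $i,j,\rho$ as listed.

| Family | General member | $i$ | $j$ | $\rho$ |
|---|---|---|---|---|
| $F_A$ | $A\otimes\xi\otimes y$ | 1 | 0 | 0 |
| $F_B$ | $\lambda\otimes B\otimes y$ | 0 | 1 | 0 |
| $T$ | tangent space at $\lambda\otimes\xi\otimes y$ | 1 | 1 | $\nu-2$ |
| $Q^\pm$ | as in Section 3 | 3 | 3 | $3(\nu-2)\pm1$ |
| $Q_A$ | $A\otimes\langle\psi,\psi_u,\psi_v\rangle$ | 3 | 0 | 0 |
| $Q_B$ | $B\otimes\langle\chi,\chi_u,\chi_v\rangle$ | 0 | 3 | 0 |
| $K_\kappa$ | $A\otimes K\otimes y$ | $\kappa$ | 0 | 0 |
| $R_\kappa^-$ | $A\otimes K\otimes y+\lambda\otimes B\otimes y$ | $\kappa$ | 1 | $-\kappa$ |
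| $R_\kappa^+$ | $R_\kappa^-+\lambda\otimes K\otimes\langle\gamma,\gamma'\rangle$ | $\kappa$ | 1 | $\kappa$ |

Note that $K_1=F_A$. All these families are stable under the product of the general linear groups of the factors, and this product acts irreducibly on the block.

For a system, let $H_A$, $H_B$ and $P$ be the sums of $i$, $j$ and $\rho$ over its members. Its excess $e$ satisfies
$$\frac{H_A}{\beta}+\frac{H_B}{\alpha}+\frac{P}{\alpha\beta}=\mu+\frac{e}{\alpha\beta}. \tag{2}$$

**Exchanges.** Besides the triple exchange, we use the *$R_\kappa$-exchange* $R_\kappa^-\subset R_\kappa^+$. It is an exchange of freedom $\kappa$ for one $F_B$ and $\kappa$ copies of $F_A$.

To verify this, take a general basis $\xi_1,\dots,\xi_\kappa$ of $K$ and arcs $y_l(t)=y+t\gamma_l+\cdots$ in $\hat Y$. The limit of
$$\lambda\otimes B\otimes y+\sum_lA\otimes\xi_l\otimes y_l(t)$$
contains $R_\kappa^-$ and the vectors $\lambda\otimes\xi_l\otimes\gamma_l$. So we may take $\Gamma=\{\lambda\otimes\xi\otimes\gamma:\xi\in K,\ \gamma\in T_y\}$.

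Both kinds of exchange preserve $H_A$ and $H_B$. Exchanges of total freedom $f$ change $P$ and $e$ by $\pm f$.

**Splitting $A$.** A member with $j=0$ appears in both summands. A member with $j>0$ is assigned to one summand, by specializing $\lambda$, or the three coefficients of $\lambda(u,v)$, into that summand. There it keeps its type. In the other summand:

- $T$ leaves $F_A$;
- $Q^\pm$ leaves $Q_A$;
- $R_\kappa^\pm$ leaves $K_\kappa$;
- $F_B$ and $Q_B$ leave nothing.

For $Q^\pm$, this follows from the formula $A\otimes\psi+\lambda(u,v)\otimes T_\psi$ for the tangent space along $\varphi$. The formula shows that $Q^\pm$ is the sum of $Q_A$ and a subspace that involves only the three coefficients of $\lambda(u,v)$ in its first factor. The other cases are immediate.

Each summand inherits the full value of $H_A$, while $H_B$, $P$ and $e$ are divided between the summands.

**Splitting $B$.** As long as only $\kappa=1$ occurs, the table is symmetric in $A$ and $B$. We can then split $B$ by the symmetric rules.

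### 5.3. The recursion

An **$A$-step** consists of three operations.

1. *Trim.* If $e\le-\beta$, add copies of $F_B$ until $-\beta<e\le0$. If $e\ge\beta$, delete copies of $F_B$ until $0\le e<\beta$.
2. *Exchange.* Perform exchanges of total freedom at least $2\beta$. The resulting systems satisfy $\pm e(S^\pm)>\beta$.
3. *Split.* In each of $S^\pm$, split $A$ into summands of dimensions $\lfloor\alpha/2\rfloor$ and $\lceil\alpha/2\rceil$. For each type with $j>0$ other than $F_B$, assign its members in proportion to these dimensions, with rounding error less than one. Assign the copies of $F_B$ so that the excess $e'$ of the first summand satisfies $0\le\pm e'<\beta$. The excess $e''$ of the second then satisfies $\pm e''>0$.

If the four resulting systems are good, then the original system is good, by splitting and Lemma 2. A **$B$-step** is defined by interchanging $A,\alpha$ with $B,\beta$.

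For now, allow the numbers of copies of $F_A$ and $F_B$ to be arbitrary integers. In §5.4 we show that they never become negative, so that every operation can actually be performed.

**The initial split.** At the start there are no copies of $F_B$, so we use tangent spaces to balance the first split. The excess is $e=sn-a(M-s)$, and $|e|<a+n$. If $|e|<n$, perform $2n$ triple exchanges. Otherwise perform none. Each system to be considered now satisfies $\pm e\ge n$ for one choice of sign.

Halve $A$ and divide the $Q^\pm$ proportionally. Reassigning one $T$ changes the excess of a half by $n$. Assign the $T$ so that $0\le\pm e'<n$, which gives $\pm e''>0$.

In either half the excess is $O(a)$, and it equals $nH_B\pm\#Q^\pm-\alpha(M-s)$. Since $M-s=qn+O(1)$, we get
$$H_A=s,\qquad H_B=q\alpha+O(\alpha),\qquad\#T=q\alpha+O(\alpha). \tag{3}$$
In particular, the required numbers of tangent spaces are positive, and each half has at least $6\alpha$ of them.

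**The schedule.** Put $\alpha_0=10^6$. On every branch, continue as follows.

- **Phase I.** Perform one $B$-step, using $2\alpha$ triple exchanges.
- **Phase II.** While $\beta>\nu$, perform an $A$-step using $2\beta$ $R_1$-exchanges, followed by a $B$-step using $2\alpha$ $R_1$-exchanges.
- **Phase III.** From now on $\beta$ is fixed. Put $\kappa=\lfloor\beta/\alpha_0\rfloor$. While $\alpha>2\alpha_0$, perform an $A$-step using $\lceil2\beta/\kappa\rceil$ $R_\kappa$-exchanges.
- **Phase IV.** Trim as in an $A$-step, and perform $\lceil217\alpha_0\nu/\kappa\rceil$ $R_\kappa$-exchanges.

After $l$ halvings, a dimension $m$ has become $\lfloor m/2^l\rfloor$ or $\lceil m/2^l\rceil$. Since $a\ge b>\nu/8$ and $\nu$ is large, throughout these phases we have
$$\beta\ge\nu/17,\qquad\alpha_0\le\alpha\le2a/3,\qquad\alpha\le2a\beta/b. \tag{4}$$
In Phases I and II we also have $\beta\le3\alpha$. After Phase I we have $\beta\le2b/3$.

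In Phases III and IV we have $\beta\le\nu$, and each step uses $O(1)$ exchanges. Phase III starts with $\alpha\le2a\nu/b\le20q'^2$, by (1). It therefore has $O(\log q')$ steps.

### 5.4. There are always enough fibres

Fix a branch. We first show that, at every moment after the initial split,
$$H_A/\beta=q'+O(1),\qquad H_B/\alpha=q+O(1). \tag{5}$$
Initially this is (3). During an $A$-step $H_A/\beta$ is constant, and during a $B$-step $H_B/\alpha$ is constant. By (2), the change in the other quantity is controlled by the changes in $e/(\alpha\beta)$ and $P/(\alpha\beta)$.

At a split, proportional rounding changes $P/(\alpha\beta)$ by $O(\nu/(\alpha\beta))=O(1/\alpha)$. This is because at most twelve types occur, each with $|\rho|\le3\nu$.

In Phases I and II, the excess and the total freedom of the exchanges in a step are $O(\alpha)$. So each step changes the quantities in (5) by $O(1/\beta)$. The same bound holds for the first trim after Phase II.

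After that trim, the excess and the total freedom are $O(\beta)$. So each later step, including Phase IV, changes the quantities in (5) by $O(1/\alpha)$.

Both sets of errors are bounded by geometric series with sum $O(1)$. This proves (5).

Next we count the members other than $F_A$ and $F_B$.

*Tangent spaces.* A split increases $\#T/(\alpha\beta)$ by $O(1/(\alpha\beta))$, and no other operation increases it. By (3),
$$\#T\le\alpha\beta\,(q+O(1))/b+O(1).$$
Hence $\#T\le\frac23q'\beta+O(a\beta/b)$. After Phase I we also have $\#T\le\frac23q\alpha+O(\alpha)$.

*Types $Q^\pm,Q_A,Q_B$.* Only $O(a)$ triple exchanges occur, all before $B$ is first split. The total number of members of types $Q^\pm,Q_B$ is inherited by both halves at a split of $B$, and divided proportionally at a split of $A$. It is therefore $O(\alpha)$. Symmetrically, the total number of members of types $Q^\pm,Q_A$ is $O(a\beta/b)$.

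*Types $R_1^\pm$.* Their number divided by $\alpha\beta$ increases by $O(1/\beta)$ in a step of Phase II, and by $O(1/(\alpha\beta))$ in a step of Phase III. These are geometric series dominated by their last terms. So their number is $O(\alpha)$, which is also $O(a\beta/b)$ by (4).

*Types $R_\kappa^\pm,K_\kappa$ in Phases III and IV.* Each step creates $O(1)$ members $R_\kappa^\pm$, and each split divides them proportionally. So there are $O(1)$ of them at any time. Together with the $K_\kappa$ they number $O(\log q')$, and they contribute $O(\beta\log q')$ to $H_A$.

Subtract these contributions from (5), and use (1). For large $C$ we get
$$\#F_A\ \ge\ \beta\Big(\frac{q'}3-O(q'/q)-O(\log q')\Big)\ \ge\ \frac{\beta q'}4\ \ge\ \frac{\beta\mu}{40}. \tag{6}$$
After Phase I we also get
$$\#F_B\ge\alpha\big(q/3-O(1)\big)>0.$$
No copies of $F_B$ are used before that point. These bounds hold after each individual operation, so the whole recursion can be performed.

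### 5.5. The final systems are good

Consider a system produced by Phase IV. It satisfies
$$\alpha_0\le\alpha\le2\alpha_0\le\nu,\qquad\nu/17\le\beta\le\nu,\qquad216\,\alpha_0\nu\le|e|=O(\nu).$$
The excess is negative for $S^-$ and positive for $S^+$. So by Lemma 2 it only remains to show that these systems are good.

At most twelve families occur, and each has size at most $9\nu$. Thus $\sigma\le108\nu$ in Lemma 1.

First remove all copies of $F_A$. By (6), their total size is at least
$$\frac{\alpha\beta\mu}{40}\ \ge\ \frac{10^6\,\nu^2}{680}\ >\ 1400\,\nu^2 .$$
The remaining system has excess at most $O(\nu)-1400\nu^2$, which is less than $-9\nu\cdot108\nu$. By Lemma 1 with $w=9\nu$, it is independent.

Now restore the copies of $F_A$, which have size $\alpha$. The members of size greater than $\alpha$ are independent, and
$$|e|\ge216\,\alpha_0\nu\ge\alpha\sigma .$$
By Lemma 1 with $w=\alpha$, the whole system is good.

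Every branch thus ends in a good system. Hence the original system of $s$ tangent spaces is good, and Theorem A follows from Terracini's lemma. ∎
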